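\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

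\title{The interacting BRST charge and the reality of the spectrum\\ of the scaling Lee--Yang model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scaling Lee--Yang model, i.e.\ the non-unitary minimal model $M(2,5)$ on a circle, perturbed by its primary field with an imaginary coupling. We prove that for every coupling of the physical sign the Hamiltonian is self-adjoint with respect to a positive definite scalar product. Its spectrum is real and discrete, it has no Jordan blocks, and its partition function is the sum of the conformal perturbation series, which converges for all couplings. The reality of the spectrum has been supported by numerical and Bethe ansatz calculations, while proofs were available for the quantum mechanical analogue. Our method is to construct interacting BRST charges for the sine-Gordon model at $\beta^2=16\pi/5$ and to identify the Lee--Yang model with the invariant subquotient which they define.
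\end{abstract}

\tableofcontents

\section{Introduction}

The Yang--Lee edge singularity in two dimensions is described by a non-unitary conformal field theory, the minimal model $M(2,5)$ \cite{Fi,Ca}. This theory has one non-trivial primary field $\Phi$. Adding $\Phi$ to the action with an imaginary coefficient gives the scaling Lee--Yang model \cite{CM}, whose Hamiltonian on a circle of length $2\pi$ is
\be\label{HLY}
H_\la=L_0+\bar L_0-\frac{c}{12}+i\la\int_0^{2\pi}\Phi(x)\,dx\,.
\ee
The invariant Hermitian form on the states is indefinite, so there is no evident reason for the eigenvalues to be real. Yurov and Zamolodchikov \cite{YZ} diagonalized finite truncations of \eqref{HLY} and found real levels for $\la>0$. For the other sign, levels collide and become complex. The integral equations for excited states \cite{BLZ,DT} agree with these data, but they rest on unproved analyticity assumptions. The Yang--Lee singularity also motivated the conjecture of Bessis and Zinn-Justin that the oscillator $p^2+ix^3$ has real spectrum (see \cite{BB}). That conjecture was proved in \cite{DDT} and generalized in \cite{Sh}. For the field theory \eqref{HLY} the question has, to our knowledge, remained open.

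An explanation has long been proposed in the physics literature. Perturbed minimal models should be quantum group restrictions of the sine-Gordon model \cite{Sm,Le,EY,RS}, with the non-local charges of \cite{BL} playing the role of Felder's BRST operator \cite{Fe,FL}. On a circle their levels should then occur among those of a twisted sine-Gordon Hamiltonian, which is Hermitian \cite{Za,FRT,TaW}. We take this picture from these works. They obtain it from exact $S$-matrices, low orders of perturbation theory, Bethe ansatz equations and numerical comparison. Our contribution is to establish it for the Hamiltonians themselves.

The tool comes from gauge theory. Rejzner \cite{Re} showed, in perturbative algebraic quantum field theory, that the quantum BV operator is on-shell the commutator with the \emph{interacting} BRST charge. In her argument the charge is placed once in the future and once in the past of a local field, and the difference is evaluated with the Ward identity. We use the same mechanism without formal power series. One of the two exponentials in the sine-Gordon potential is treated as the interaction, and we construct the corresponding interacting BRST charges and Virasoro generators. The other exponential becomes an interacting field which commutes with the charges, and on their cohomology it is a multiple of $\Phi$. Our main result, Theorem \ref{main}, is that for every $\la>0$
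\be\label{main:1}
H_\la\ \cong\ H_{\mathrm{sG}}(\mu)\big|_{\Kc}\,,\qquad \la=\frac{5}{4\pi}\,\Delta(\tfrac15)^{1/2}\Delta(\tfrac35)^{3/2}\mu^2\,,
\ee
where $\Delta(x)=\Gamma(x)/\Gamma(1-x)$, the operator $H_{\mathrm{sG}}(\mu)$ is a self-adjoint sine-Gordon Hamiltonian, and $\Kc$ is a reducing subspace. In particular $H_\la$ has real eigenvalues $E_j(\la)$ and a complete set of eigenvectors. We also show that
\be\label{main:2}
\sum_j e^{-\tau E_j(\la)}=Z(\tau,\la)\,,
\ee
where $Z$ is the sum of the conformal perturbation series. So the eigenvalues are determined by the conformal field theory alone, and not by our choice of Hilbert space.

In Section \ref{sec:cft} we define the model and recall the free field formalism. In Section \ref{sec:dyn} we construct the Hamiltonians and show that the operator products we need exist at equal times. Section \ref{sec:brst} contains the construction of the interacting charges, the computation of their cohomology and the proof of \eqref{main:1} and \eqref{main:2}. Apart from standard operator theory \cite{Ka} and the free field formalism, we use two published results: the cohomology of Felder's complex and the complex Selberg integral.

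\section{Conformal field theory}\label{sec:cft}

\subsection{Kinematical structure}

Put $c=-22/5$ and $h=-1/5$, and let $L(h')$ be the irreducible Virasoro module with central charge $c$ and lowest weight $h'$. The state space of the Lee--Yang theory is
\[
\Mc=\Mc_0\oplus\Mc_1\,,\qquad \Mc_0=L(0)\otimes L(0)\,,\qquad \Mc_1=L(h)\otimes L(h)\,.
\]
It is the algebraic direct sum of the finite dimensional eigenspaces of $H_*=L_0+\bar L_0-c/12$. We denote the corresponding projections by $p_E$.

A linear map $\ph:\Mc\to\prod_E p_E\Mc$ is called \emph{primary} if
\be\label{primary}
[L_n-L_0,\ph]=nh\,\ph\,,\qquad [\bar L_n-\bar L_0,\ph]=nh\,\ph\,,\qquad n\in\ZZ\,.
\ee
These relations determine $\ph$ from its four matrix elements $\ph_{ij}$ between the lowest vectors of $\Mc_j$ and $\Mc_i$. The relation for $n=-1$ gives $\ph_{00}=0$. The Lee--Yang field at $x=0$ is the primary map $\Phi$ with \cite{Ca,DF}
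\be\label{OPE}
\Phi_{01}=\Phi_{10}=1\,,\qquad \Phi_{11}=\tfrac{i}{5}\,\Delta(\tfrac15)^{3/2}\Delta(\tfrac25)^{1/2}\approx 1.9113\,i\,.
\ee
We set $\Phi(x)=e^{ix(L_0-\bar L_0)}\Phi\, e^{-ix(L_0-\bar L_0)}$ and $U=i\int_0^{2\pi}\Phi(x)dx$, so that \eqref{HLY} is the infinite matrix $H_*+\la U$. For $\la>0$ the first order shift of the ground state energy is negative.

The conformal perturbation series for the partition function is
\be\label{Z}
Z(\tau,\la)=\sum_{n\ge0}(-\la)^n\int_{s_0+\dots+s_n=\tau}\Tr_{\Mc}\big(e^{-s_0H_*}Ue^{-s_1H_*}\cdots Ue^{-s_nH_*}\big)\,ds\,,
\ee
where all $s_i>0$. The trace means the sum over levels obtained by inserting the $p_E$, so no scalar product on $\Mc$ enters \eqref{Z}.

\subsection{Free fields and symmetries}

Let $F[q]$ be the Fock space of the oscillators $[a_n,a_{n'}]=n\delta_{n+n',0}$, $a_n^*=a_{-n}$, with $a_0=q$ and level operator $N$. On the Euclidean cylinder we use the coordinate $w=\tau+ix$ and write $\pa=\pa_w$, $\bar\pa=\pa_{\bar w}$. The chiral vertex operators are
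\[
V_\ga(w)=e^{\ga(q+\ga/2)w}\exp\Big(\ga\sum_{n>0}\frac{a_{-n}}{n}e^{nw}\Big)\exp\Big(-\ga\sum_{n>0}\frac{a_{n}}{n}e^{-nw}\Big):F[q]\to F[q+\ga]\,.
\]
The second chirality is marked by a bar and depends on $\bar w$. We fix
\[
\al=\frac{2}{\sqrt5}\,,\qquad \rho=-\frac{3\al}{4}\,,\qquad F_m=F[m\al/4]\quad (m\ \text{odd})\,.
\]
The operators
\[
\ell_n=\tfrac12\sum_j :\!a_{n-j}a_j\!:-\,\rho\, n\,a_n-\tfrac12\rho^2\delta_{n,0}
\]
represent the Virasoro algebra with central charge $1-12\rho^2=c$. The lowest weight of $F_m$ is $(m^2-9)/40$, and
\be\label{cov}
[\ell_n,V_\ga(w)]=e^{nw}(\pa+nh_\ga)V_\ga(w)\,,\qquad h_\ga=\tfrac12\ga^2-\rho\ga\,.
\ee

We need the fields
\[
V_\pm=V_{\pm\al}\otimes\bar V_{\pm\al}\,,\qquad J=V_{-5\al/2}\otimes1\,,\qquad \Xi=V_{-3\al/2}\otimes\bar V_{\al}\,,
\]
and the mirror images $\bar J$, $\bar\Xi$. By \eqref{cov}, the weights of $V_+$, $V_-$, $J$ and $\Xi$ are $(1,1)$, $(h,h)$, $(1,0)$ and $(0,1)$. These fields act between the Hilbert spaces
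\[
\Hc^{r,\bar r}=\bigoplus_{k\in\ZZ}\Hc_k^{r,\bar r}\,,\qquad \Hc_k^{r,\bar r}=F_{3+4k-10r}\otimes\bar F_{3+4k-10\bar r}\,,
\]
where they are periodic in $x$. We think of $r,\bar r\in\ZZ$ as ghost numbers and often omit them. The fields $V_\pm$ shift $k$ by $\pm1$, the field $J$ raises $r$, and $\Xi$ raises both $r$ and $k$. The free Hamiltonian is
\[
H_0=\ell_0+\bar\ell_0-\tfrac{c}{12}=\tfrac12(a_0^2+\bar a_0^2)+N+\bar N-\tfrac1{12}\,.
\]
Its spectrum lies in $-\frac1{30}+\frac15\NN_0$, and its minimum on $\Hc_k$ grows like $k^2$. We write $\oint_\tau=\frac1{2\pi}\int_0^{2\pi}dx$ for the average over the circle at time $\tau$, and $\oint=\oint_0$.

By Wick's theorem, a time-ordered product of these fields equals the normal ordered product times one factor for each pair of fields. For charges $(\ga,\bar\ga)$, $(\ga',\bar\ga')$ at $w$, $w'$ this factor is $s^{\ga\ga'}\bar s^{\bar\ga\bar\ga'}$, where $s=2\sinh\frac{w-w'}2$. Explicitly,
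\be\label{pairs}
\begin{array}{c|cccc}
 &V_+&V_-&\Xi&J\\ \hline
V_+&|s|^{8/5}&|s|^{-8/5}&|s|^{8/5}s^{-2}&s^{-2}\\
\Xi&|s|^{8/5}s^{-2}&|s|^{-8/5}s^{2}&|s|^{8/5}s&s^{3}\\
J&s^{-2}&s^{2}&s^3&s^5
\end{array}
\ee
The normal ordered product is symmetric and causes no singularities. Indeed, if all times lie in $[\tau_-,\tau_+]$ and $\delta>0$, then
\be\label{normal}
e^{-(\tau_++\delta)H_0}:\!\cdots\!:e^{(\tau_--\delta)H_0}
\ee
is bounded on each $\Hc_k$ and smooth in the positions, with locally uniform bounds. To see this, move the two outer factors between the creation and the annihilation exponentials. The coefficients of both exponentials then decay geometrically, and they are separated by $e^{-2\delta H_0}$.

\section{Dynamics}\label{sec:dyn}

\subsection{The sine-Gordon Hamiltonian}

We begin with a form bound for the potential. Fix $\theta=19/20$.

\begin{lemma}\label{form}
Let $\ga$ be real with $\ga^2\le17/20$, and let $\ga(q-\bar q)\in\ZZ$. On $F[q]\otimes\bar F[\bar q]$ the form $W_\ga=\oint V_\ga\otimes\bar V_\ga$ satisfies
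\[
|\langle\chi,W_\ga\psi\rangle|\le C\,\|(1+N+\bar N)^{\theta/2}\chi\|\,\|(1+N+\bar N)^{\theta/2}\psi\|\,,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Write the oscillator part of $V_\ga(ix)$ as $Y(x)=\sum_nY_ne^{inx}$, where $Y_n$ raises the level by $n$. We use two bounds. The first one,
\be\label{CAR}
\Big\|\sum_nc_nY_n\Big\|\le\|(c_n)\|_{\ell^2}\,,
\ee
is well known (see \cite{CS,JT} and the references there). For $\ga^2=1$ it follows from the anticommutation relations, since $Y$ is then a free fermion field restricted to one charge sector. For $\ga^2<1$ put $\ga'=(1-\ga^2)^{1/2}$. The tensor product of the fields with charges $\ga$ and $\ga'$ is the field of charge $1$ built from the oscillators $\ga a_n\otimes1+\ga'1\otimes a_n$. Its vacuum expectation value in the second factor is $Y$, which gives \eqref{CAR}.

The second bound is
\be\label{point}
\|e^{-\ep N}Y(x)e^{-\ep N}\|\le(1-e^{-\ep})^{-\ga^2/2}\,.
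\ee
It suffices to take $x=0$. The $n$-th oscillator, with normalized annihilator $b$, contributes the factor $e^{db^*}t^{b^*b}e^{-db}$, where $t=e^{-2\ep n}$ and $d^2=\ga^2t/n$. Multiplied on the right by $(-1)^{b^*b}$, this is $e^{d^2/(1+t)}$ times the conjugate of $(-t)^{b^*b}$ by a Weyl operator. Its norm is therefore $e^{d^2/(1+t)}\le\exp(\ga^2e^{-\ep n}/2n)$. The product over $n$ gives \eqref{point}.

Let $P_M$ project onto $N+\bar N<M$. Let $L\le M$ be powers of two, and let $\psi=P_L\psi$. We have $W_\ga=\sum_nY_n\otimes\bar Y_{n+\ga(q-\bar q)}$. Divide $[0,M)$ into intervals $I$ of length $L$, and let $\pi_I$ project onto $N\in I$. At most $2L$ values of $n$ contribute to $\pi_IW_\ga\psi$. Hence
\[
\pi_IW_\ga\psi=\oint\big(\pi_IY(x)\otimes Z_I(x)\big)\psi\,,
\]
where $Z_I(x)$ is a sum of at most $2L$ modes $\bar Y_n$ with coefficients of modulus one. By \eqref{CAR}, $\|Z_I(x)\|^2\le2L$. Summing the squared norms over $I$ and using \eqref{point} with $\ep=1/M$, we obtain
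\[
\|P_MW_\ga P_L\|^2\le C\,L\,M^{\ga^2}\le C\,(LM)^{(1+\ga^2)/2}\,.
\]
The case $L>M$ follows from $W_\ga^*=W_{-\ga}$. Since $(1+\ga^2)/2\le37/40<\theta$, summation over dyadic shells completes the proof.
\end{proof}

Let $\Hc_\pm$ be the Hilbert spaces with norms $\|\psi\|_\pm=\|(1+H_0)^{\pm\theta/2}\psi\|$. By Lemma \ref{form}, the operators $W_\pm=\oint V_\pm$ are bounded from $\Hc_+$ to $\Hc_-$. Fix $\mu>0$. For $\nu\in\CC$ the form sum
\[
H(\nu)=H_0+\mu W_++\nu W_-
\]
is $m$-sectorial with compact resolvent, and it is a holomorphic family of type (B) in $\nu$ \cite[Ch.~VI, VII]{Ka}. The operator $H(\mu)$ is self-adjoint. On $\Hc^{0,0}$ it is the sine-Gordon Hamiltonian
\[
H_{\mathrm{sG}}(\mu)=H_0+\frac\mu\pi\int_0^{2\pi}:\!\cos\beta\phi(x)\!:dx\,,\qquad\beta^2=4\pi\al^2=\frac{16\pi}5\,,
\]
on wave functions which acquire the phase $e^{3\pi i/2}$ under $\phi\to\phi+2\pi/\beta$.

The semigroup $e^{-\tau H(\nu)}$ is given by its Dyson series in $\mu W_++\nu W_-$. For $s\le\tau$, the norm of $e^{-sH_0}:\Hc_-\to\Hc_+$ is $O(s^{-\theta})$. So the $n$-th term is bounded by $C^n/\Gamma(n(1-\theta)+1)$. A bound of the same form holds in trace norm, because one of the $n+1$ time intervals has length at least $\tau/(n+1)$, and $\Tr e^{-sH_0}\le e^{C/s}$. The same estimates show that $e^{-\ep H(\nu)}\to1$ strongly on $\Hc_+$ as $\ep\downarrow0$.

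\subsection{Changing the free theory}

We now include $\mu W_+$ in the unperturbed Hamiltonian and put
\[
K=H(0)=H_0+\mu W_+\,.
\]
This operator is triangular with respect to $k$, and it may have Jordan blocks. Let $\Pi_E$ be its Riesz projections, $\Vc_E$ their ranges, and $\Vc=\bigoplus_E\Vc_E$ the algebraic direct sum. The components of a vector $\psi$ in the spaces $\Hc_k$ are denoted by $\psi_k$.

\begin{prop}\label{K}
\begin{enumerate}
\item[(a)] The operators $K$ and $H_0$ have the same spectrum. For $\tau>0$,
\[
e^{-\tau K}=\sum_Ee^{-\tau K}\Pi_E\,,\qquad\|e^{-\tau K}\Pi_E\|_{\Hc_-\to\Hc_+}\le e^{-\tau E+o(E)}\,.
\]
\item[(b)] If $\psi\in\Vc$, then $\psi_k=0$ for all sufficiently negative $k$. Filter $\Vc$ by the position of the first non-zero component. Taking this component identifies $\gr\Vc_E$ with $\ker(H_0-E)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R=(H_0-z)^{-1}$, where $z$ has distance at least $1/20$ from the spectrum of $H_0$. As a map from $\Hc_-$ to $\Hc_+$, $R$ has norm at most $C(1+|z|)$. On $\Hc_k$ with $k^2\ge C(1+|z|)$ its norm is at most $C|k|^{2\theta-2}$. Each term of the series
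\be\label{Neumann}
\sum_{n\ge0}(-\mu)^nR(W_+R)^n
\ee
runs through consecutive values of $k$. For all but $O(1+|z|^{1/2})$ of these values, $\mu W_+R$ has norm at most $1/2$. So the series converges to $(K-z)^{-1}$ and has norm $e^{o(|z|)}$. For $z$ closer to the spectrum of $H_0$, but not in it, the series converges for the same reason. The contour integral for $e^{-\tau K}$ is therefore the sum of its residues, and these obey the stated bound.

For $\psi\in\Vc_E$ put $\psi'=(K-E)\psi$. Then
\be\label{rec}
(H_0-E)\psi_k=\psi'_k-\mu W_+\psi_{k-1}\,.
\ee
We argue by induction on the least $j$ with $(K-E)^j\psi=0$. For very negative $k$ we have $\psi'_k=0$, so $\|\psi_k\|_+\le\frac12\|\psi_{k-1}\|_+$. These norms are bounded, and hence they vanish. The first non-zero component of $\psi$ is annihilated by a power of $H_0-E$, and therefore by $H_0-E$. Conversely, if $\xi\in\Hc_k$ and $H_0\xi=E\xi$, then \eqref{Neumann} shows that $\Pi_E\xi$ has first component $\xi$. This proves (b) and the equality of the spectra.
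\end{proof}

The adjoint $K^*=H_0+\mu W_-$ has the same properties, with the order of $k$ reversed. We denote the span of its generalized eigenvectors by $\Vc^*$. The scalar product makes $\Vc^*_E$ dual to $\Vc_E$.

\begin{exa}[The two lowest levels]\label{lowest}
Let $\Omega_m$ be the lowest vector of $F_m\otimes\bar F_m$. On $\Hc^{0,0}$ the two lowest eigenvalues of $H_0$ are $-1/30$ and $11/30$. They are simple, with eigenvectors $\Omega_{-1}$ and $\Omega_3$. If $\Omega$ is one of these vectors and $E$ is its energy, the corresponding eigenvectors of $K$ and $K^*$ are
\[
\sum_{n\ge0}\big(-\mu(H_0-E)^{-1}W_+\big)^n\Omega\,,\qquad\sum_{n\ge0}\big(-\mu(H_0-E)^{-1}W_-\big)^n\Omega\,.
\]
Their scalar product is $1$. We call them $\psi^{(1)},\chi^{(1)}$ for $\Omega=\Omega_{-1}$, and $\psi^{(0)},\chi^{(0)}$ for $\Omega=\Omega_3$.
\end{exa}

\subsection{Products at equal times}\label{sec:equal}

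The BRST charge is too singular to be defined by form bounds. We will use an integral representation of the vectors in $\Vc$ instead.

\begin{lemma}\label{Coulomb}
Every component of a vector in $\Vc$ is a finite sum of vectors
\be\label{Cvec}
\int_{-T<\tau_n<\dots<\tau_1<0}V_+(w_1)\cdots V_+(w_n)\,e^{(\tau_n-1)H_0}\,\xi(w_1,\dots,w_n)\,d^2w_1\cdots d^2w_n\,,
\ee
where $T<\infty$ and $\xi$ is a bounded measurable function with values in one of the spaces $\Hc_k$. For $n=0$ we mean $e^{-H_0}\xi$. The integral is taken in matrix elements with vectors of finite energy.
\end{lemma}

\begin{proof}
By \eqref{pairs} and \eqref{normal} the integrand has bounded matrix elements. Equation \eqref{rec} implies
\[
\psi_k=e^{-(H_0-E)}\psi_k+\int_0^1e^{-s(H_0-E)}\big(\psi'_k-\mu W_+\psi_{k-1}\big)\,ds\,.
\]
The first term has the form \eqref{Cvec} with $n=0$. In the second term $e^{-sH_0}$ shifts all positions by $-s$. If $\psi'_k$ is of the form \eqref{Cvec}, its average over $s$ is again of this form. If $\psi_{k-1}$ is of the form \eqref{Cvec}, then $W_+$ adds a vertex on the circle, and the integral over $s$ supplies its time coordinate. The claim follows by induction on $k$ and on the least $j$ with $(K-E)^j\psi=0$.
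\end{proof}

Similarly, the components of $\langle\chi,\cdot\,\rangle$, for $\chi\in\Vc^*$, are integrals of products of $V_+$ over strips in $\tau>0$.

Let $\widehat\Hc$ be the space of sequences $(\psi_k)$, vanishing for very negative $k$, where each $\psi_k$ is a formal sum of eigenvectors of $H_0$ with $e^{-\ep H_0}\psi_k\in\Hc_k$ for all $\ep>0$. The operators $\ell_n$ and the modes of $J$ act on this space. If $\Oc$ is the average of a field over the circle, with a smooth weight, we define
\be\label{Abel}
\Oc\psi=\lim_{\ep\downarrow0}\Oc\,e^{-\ep H_0}\psi\,,\qquad\psi\in\widehat\Hc\,,
\ee
provided that all matrix elements with vectors of finite energy converge. For $W_+$ on $\Hc_+$ this agrees with the previous definition.

To take such limits we use Vitali's theorem: on a finite measure space, convergence almost everywhere together with a bound in some $L^p$, $p>1$, implies convergence in $L^1$.

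\begin{lemma}\label{products}
Let $\psi\in\Vc$, and let $\Oc$, $\Oc'$ be weighted averages of $V_+$ or $\Xi$.
\begin{enumerate}
\item[(a)] The vector $\Oc\psi$ exists and lies in $\widehat\Hc$. The same holds for weighted averages of first derivatives of $V_+$ and $\Xi$.
\item[(b)] The product $\Oc'(\Oc\psi)$ exists and equals $\pm\,\Oc(\Oc'\psi)$. The minus sign occurs exactly when both fields are $\Xi$.
\end{enumerate}
The same statements hold with $\bar\Xi$ in place of $\Xi$.
\end{lemma}

\begin{proof}
Insert \eqref{Cvec} and apply Wick's theorem. By \eqref{normal}, only the pair factors matter, and those between two fields $V_+$ are bounded together with their first derivatives.

In (a), let $y$ be the point on the circle. Each $w_j$ contributes at worst $|w_j-y|^{-2/5}$, and a derivative can change one of these factors to $|w_j-y|^{-7/5}$. The $w_j$ are integrated over two dimensions, so the integrand is bounded in $L^p$ for some $p>1$, uniformly in $\ep$. The limit is thus the Wick integral at $\ep=0$. After applying $e^{-\delta H_0}$, this integral converges in norm by \eqref{normal}. Hence $\Oc\psi\in\widehat\Hc$.

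In (b) there are two points $y,y'$ on circles, and the integrand is bounded by a constant times
\[
|y-y'|^{-2/5}\prod_j|w_j-y|^{-2/5}|w_j-y'|^{-2/5}\,.
\]
This is again uniformly bounded in some $L^p$. Both products are therefore given by Wick integrals at $\ep=0$. These differ only by $s\to-s$ in the factor for the pair $(y,y')$, and \eqref{pairs} gives the sign.
\end{proof}

The next lemma allows us to recognize elements of $\Vc$ inside $\widehat\Hc$.

\begin{lemma}\label{regular}
Let $\psi\in\widehat\Hc$. Suppose that $W_+\psi$ exists in the sense of \eqref{Abel} and that $(H_0+\mu W_+-E)\psi\in\Vc_E$. Then $\psi\in\Vc_E$.
\end{lemma}

\begin{proof}
The components satisfy \eqref{rec} with $\psi'\in\Vc_E$. Off a finite dimensional kernel, $(H_0-E)^{-1}$ maps $\Hc_-$ to $\Hc_+$. So $\psi_k\in\Hc_+$ for all $k$, by induction. For large $k$ we get $\|\psi_k\|_+\le C\|\psi'_k\|+\frac12\|\psi_{k-1}\|_+$, and hence $\psi\in\Hc_+$. Now $H_0\psi\in\Hc_-$, so $\psi$ lies in the form domain of $H_0$. Therefore $\psi$ is in the domain of $K$, and $(K-E)\psi\in\Vc_E$.
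\end{proof}

\section{BRST charges}\label{sec:brst}

\subsection{The free BRST charge}

The free BRST charge is $Q_0=\oint J$, and its mirror image is $\bar Q_0=\oint\bar J$. Since $J$ has weight $1$, the charge $Q_0$ commutes with all $\ell_n$. The factor $s^5$ in \eqref{pairs} gives $Q_0^2=0$. We recall the cohomology of $Q_0$, computed by Felder \cite{Fe}. For a statement which includes the boundary of the Kac table, here $m\equiv5\bmod10$, see \cite{TW}.

\begin{thm}\label{Felder}
For odd $m$, the cohomology of $F_{m+10}\xrightarrow{Q_0}F_m\xrightarrow{Q_0}F_{m-10}$ is $L(0)$ if $m=\pm3$, is $L(h)$ if $m=\pm1$, and vanishes otherwise.
\end{thm}

The graded commutator of $Q_0$ with a field is the residue of the product of $J$ with that field. From \eqref{pairs} we obtain
\be\label{Q0}
[Q_0,V_-]=0\,,\qquad Q_0\Xi+\Xi Q_0=0\,,\qquad[Q_0,V_+]=\tfrac53\,\pa\,\Xi\,.
\ee
In the last formula the residue is $\pa_{w'}:\!J(w')V_+(w)\!:$ at $w'=w$, and $\frac53$ is the ratio of the left charges of $J$ and $\Xi$. This formula shows that $Q_0$ does not commute with $K$, so the charge has to be corrected.

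\subsection{The interacting BRST charge}

We define
\be\label{charges}
\begin{aligned}
Q&=Q_0+\frac{5\mu}{6}\oint\Xi\,,&\qquad\bar Q&=\bar Q_0+\frac{5\mu}{6}\oint\bar\Xi\,,\\
L_n&=\ell_n+\frac\mu2\oint e^{nw}V_+\,,&\qquad\bar L_n&=\bar\ell_n+\frac\mu2\oint e^{n\bar w}V_+\,.
\end{aligned}
\ee
The expressions for $Q$ and $\bar Q$ are those of the non-local charges in \cite{BL}. The expressions for $L_n$ and $\bar L_n$ are familiar from Liouville theory \cite{CT,BG}. Note that $L_0+\bar L_0-c/12=K$.

\begin{prop}\label{algebra}
The operators \eqref{charges} define maps
\[
L_n,\bar L_n:\Vc^{r,\bar r}\to\Vc^{r,\bar r}\,,\qquad Q:\Vc^{r,\bar r}\to\Vc^{r+1,\bar r}\,,\qquad\bar Q:\Vc^{r,\bar r}\to\Vc^{r,\bar r+1}\,.
\]
The $L_n$ and $\bar L_n$ form two commuting Virasoro algebras with central charge $c$. They commute with $Q$ and $\bar Q$, and $Q^2=\bar Q^2=0$. All these maps preserve the filtration, and they induce $\ell_n$, $\bar\ell_n$, $Q_0$, $\bar Q_0$ on $\gr\Vc$.
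\end{prop}

\begin{proof}
Each operator has the form $X=X_0+\frac\mu2\oint\xi_X$. Let $X,Y$ be two of them, other than the pair $Q,\bar Q$, and let $\psi\in\Vc$. By Lemma \ref{products}(a), $Y\psi\in\widehat\Hc$.

We check that $X(Y\psi)$ exists. The operator $Y_0$ commutes with $e^{-\ep H_0}$ up to a factor which tends to $1$. By \eqref{cov} and \eqref{Q0}, its graded commutator with $\xi_X$ is a combination of $V_+$, $\Xi$ or $\bar\Xi$ and their first derivatives. So $(\oint\xi_X)Y_0\psi$ exists by Lemma \ref{products}(a), and the free commutation relations hold in the limit \eqref{Abel}. The terms of order $\mu^2$ exist by Lemma \ref{products}(b), and they cancel in the graded commutator. Thus
\[
[X,Y]\psi=[X_0,Y_0]\psi+\frac\mu2\oint\big([X_0,\xi_Y]+[\xi_X,Y_0]\big)\psi\,,
\]
with graded commutators throughout. By \eqref{cov} and \eqref{Q0}, the integrand is as follows:
\[
\begin{array}{ll}
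(L_n,L_{n'}):&e^{n'w}\pa(e^{nw}V_+)-e^{nw}\pa(e^{n'w}V_+)=(n-n')\,e^{(n+n')w}V_+\,,\\[3pt]
(L_n,\bar L_{n'}):&(\pa-\bar\pa)(e^{nw+n'\bar w}V_+)\,,\\[3pt]
(L_n,Q):&\frac53\big(e^{nw}\pa\Xi-e^{nw}\pa\Xi\big)=0\,,\\[3pt]
(\bar L_n,Q):&\frac53(\bar\pa-\pa)(e^{n\bar w}\Xi)\,,\\[3pt]
(Q,Q):&0\,.
\end{array}
\]
The second and fourth expressions average to zero, because $\pa-\bar\pa=-i\pa_x$. The remaining pairs are mirror images of these. This proves all the relations on $\psi$.

In particular, for $\psi\in\Vc_E$ we have $(K-E+n)X\psi=X(K-E)\psi$, where $n$ is the mode number of $X$ and $n=0$ for the BRST charges. Lemma \ref{regular} and induction on the least $j$ with $(K-E)^j\psi=0$ give $X\psi\in\Vc_{E-n}$. Finally, $X_0$ preserves $k$ and $\xi_X$ raises it, which proves the last assertion.
\end{proof}

We now turn to the interacting field which corresponds to $V_-$. For $\chi\in\Vc^*$ and $\psi\in\Vc$ we write $\chi_\ep=e^{-\ep H_0}\chi$ and $\psi_\ep=e^{-\ep H_0}\psi$. The following theorem is the analogue of the main result of \cite{Re} in our setting.

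\begin{thm}\label{Ward}
The limit
\[
\langle\chi,\ph\,\psi\rangle=\lim_{\ep\downarrow0}\langle\chi_\ep,V_-(0)\psi_\ep\rangle
\]
exists and defines a linear map $\ph:\Vc\to\prod_E\Vc_E$. It commutes with $Q$ and $\bar Q$, and it satisfies \eqref{primary}.
\end{thm}

\begin{proof}
By Proposition \ref{K}(b), only finitely many components of $\chi$ and $\psi$ contribute. Lemma \ref{Coulomb} expresses the matrix element as a Wick integral with fields $V_+$ on both sides of the origin. Its singular part is $\prod_j|w_j|^{-8/5}$, so the limit exists.

For $X$ as in \eqref{charges}, let $X^\dagger=X_0^*+\frac\mu2(\oint\xi_X)^*$. Reflecting time and reversing all charges leaves the table \eqref{pairs} unchanged. So the proof of Proposition \ref{algebra} shows that $X^\dagger$ preserves $\Vc^*$.

Let $X(\tau)=X_0+\frac\mu2\oint_\tau\xi_X$ be the same charge placed at time $\tau$. If $X$ has mode number $n$, then
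\[
X(-\ep)\psi_\ep=e^{-n\ep}(X\psi)_\ep\,,\qquad\langle\chi_\ep,X(\ep)\,\cdot\,\rangle=e^{n\ep}\langle(X^\dagger\chi)_\ep,\cdot\,\rangle\,.
\]
Let $Y$ be either $1$ or $V_-(0)$. Placing the charge in the future and in the past of $Y$, we obtain
\be\label{split}
\begin{aligned}
&\lim_{\ep\downarrow0}\Big(\langle(X^\dagger\chi)_\ep,Y\psi_\ep\rangle-\langle\chi_\ep,Y(X\psi)_\ep\rangle\Big)\\
&\qquad=\lim_{\ep\downarrow0}\Big\langle\chi_\ep,\Big([X_0,Y]+\frac\mu2\Big(\oint_\ep\xi_X\Big)Y-\frac\mu2\,Y\oint_{-\ep}\xi_X\Big)\psi_\ep\Big\rangle\,.
\end{aligned}
\ee
This identity is linear in $X$. The last two terms are Wick integrals whose integrands have the same limit almost everywhere, since the relevant pair factors are even in $s$. So they cancel whenever the integrands are uniformly bounded in some $L^p$, $p>1$. Let $y$ be the position of $\xi_X$. There are three cases.

For $Y=1$ the singular part is at worst $\prod_j|w_j-y|^{-2/5}$. The terms cancel, and we conclude that $X^\dagger$ is the transpose of $X$.

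For $Y=V_-(0)$ and $X=Q$ the singular part is
\[
|y|^{2/5}\prod_{j=1}^{l}|w_j|^{-8/5}|w_j-y|^{-2/5}\,.
\]
For $p$ slightly larger than $1$, the integral of its $p$-th power over the $w_j$ is at most $C|y|^{2p/5-2l(p-1)}$, which is bounded. The terms cancel again. Since $[Q_0,V_-]=0$, equation \eqref{split} gives $Q\ph=\ph Q$.

For $Y=V_-(0)$ and $X=L_n-L_0$ we have $\xi_X(y)=(e^{ny}-1)V_+(y)$. The prefactor vanishes at $y=0$, so the singular part is $|y|^{-3/5}\prod_j|w_j|^{-8/5}$. This is uniformly bounded in some $L^p$, with $y$ integrated over the circle. By \eqref{cov}, $[\ell_n-\ell_0,V_-(0)]=nhV_-(0)$, and \eqref{split} gives the first relation in \eqref{primary}. The other chirality is treated in the same way.
\end{proof}

The momentum $L_0-\bar L_0=\ell_0-\bar\ell_0$ commutes with $K$, and $W_-$ is the average of $V_-(0)$ over rotations. Therefore
\be\label{blocks}
\Pi_EW_-\Pi_{E'}=\oint e^{ix(L_0-\bar L_0)}\,\Pi_E\,\ph\,\Pi_{E'}\,e^{-ix(L_0-\bar L_0)}\,.
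\ee

\subsection{The cohomology}

In ghost number zero we consider the subspaces
\[
A=\ker Q\cap\ker\bar Q\subset\Vc^{0,0}\,,\qquad B=A\cap\big(Q\Vc^{-1,0}+\bar Q\Vc^{0,-1}\big)\,.
\]
With this definition we will not need the anticommutator of $Q$ and $\bar Q$. By Proposition \ref{algebra}, $A$ and $B$ are modules over the two Virasoro algebras. By Theorem \ref{Ward}, they are preserved by the operators $\Pi_E\ph\,\Pi_{E'}$.

\begin{prop}\label{cohomology}
As a module over the two Virasoro algebras, $A/B$ is isomorphic to $\Mc$.
\end{prop}

\begin{proof}
All modules in this proof are direct sums of finite dimensional generalized eigenspaces of $L_0+\bar L_0$, with eigenvalues in a lattice and bounded below. The character of such a module is a unique sum of characters of modules $L(h')\otimes L(h'')$. The multiplicities of these factors are additive in exact sequences. We call a factor \emph{minimal} if both $h'$ and $h''$ belong to $\{0,h\}$.

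The filtration is finite on each $\Vc_E$, and we have $\gr\ker Q\subset\ker Q_0$ and $\gr\im Q\supset\im Q_0$. So $\ker Q/\im Q$ has the character of a subquotient of the cohomology of $Q_0$. By Theorem \ref{Felder}, all its factors have $h'\in\{0,h\}$. The module $A/B$ is a subquotient of $\ker Q/\im Q$, and also of $\ker\bar Q/\im\bar Q$. Hence all factors of $A/B$ are minimal.

If $|m|\ge5$, the lowest weight of $F_m$ is positive. A minimal factor can therefore occur in $F_m\otimes\bar F_{\bar m}$ only if $|m|,|\bar m|\le3$. In $\Vc^{\pm1,0}$ and $\Vc^{0,\pm1}$ we have $|m-\bar m|=10$, so these modules have no minimal factors. In $\Vc^{0,0}$ we have $m=\bar m\in3+4\ZZ$. Its minimal factors are $\Mc_0$, from $m=3$, and $\Mc_1$, from $m=-1$, each with multiplicity one.

Now $\Vc^{0,0}/A$ embeds into $\Vc^{1,0}\oplus\Vc^{0,1}$, and $B$ is a subquotient of $\Vc^{-1,0}\oplus\Vc^{0,-1}$. Neither has a minimal factor. So the factors of $A/B$ are exactly $\Mc_0$ and $\Mc_1$. Their weights are different modulo $\ZZ$, and hence $A/B$ is their direct sum.
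\end{proof}

To identify the field induced by $\ph$ we use the complex Selberg integrals \cite{DF,Ao}. With $g=\al^2/2=2/5$, they read
\begin{align*}
I_1(u,v)&=\int_{\CC}|z|^{2u}|1-z|^{2v}\,d^2z=\pi\,\Delta(1+u)\Delta(1+v)\Delta(-1-u-v)\,,\\
I_2(u,v)&=\int_{\CC^2}|z_1-z_2|^{4g}\prod_{j=1}^2|z_j|^{2u}|1-z_j|^{2v}\,d^2z_j\\
&=2\pi^2\,\frac{\Delta(2g)}{\Delta(g)}\prod_{j=0}^1\Delta(1+u+jg)\,\Delta(1+v+jg)\,\Delta\big(-1-u-v-(1+j)g\big)\,.
\end{align*}
They converge for $u,v>-1$, provided that $u+v<-1$ in the first case and $u+v<-1-2g$ in the second.

\begin{prop}\label{constants}
The isomorphism $A/B\cong\Mc$ can be chosen so that $\ph$ induces $i\kappa\,\Phi$, where
\[
\kappa=\tfrac52\,\Delta(\tfrac15)^{1/2}\Delta(\tfrac35)^{3/2}\,\mu\,.
\]
\end{prop}

\begin{proof}
The induced map is primary, so it suffices to compute its matrix elements between the lowest vectors. These vectors have the energies $11/30$ and $-1/30$, which are simple eigenvalues of $K$. In the notation of Example \ref{lowest}, the matrix elements are therefore $\ph_{ij}=\langle\chi^{(i)},W_-\psi^{(j)}\rangle$.

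Only the leading components contribute to $\ph_{10}$, so $\ph_{10}=1$.

In $\ph_{11}$ there is one factor $W_+$, which comes from $\psi^{(1)}$ or from $\chi^{(1)}$. The energy denominators are positive. Writing them as time integrals and putting $z=e^w$, we get
\be\label{c11}
\ph_{11}=-\frac{\mu}{2\pi}\,I_1\big(-\tfrac45,-\tfrac45\big)=-\frac\mu2\,\Delta(\tfrac15)^2\Delta(\tfrac35)\,.
\ee

The element $\ph_{01}$ is a sum of three terms, each with two factors $W_+$. Here one denominator is not positive, so we deform the charges. Replace $\Omega_{-1}$ by the lowest vector of $F[q]\otimes\bar F[q]$, replace $W_-$ by $W_\ga$ with $\ga$ slightly smaller than $-\al$, and replace $\Omega_3$ by the lowest vector of charge $q+2\al+\ga$. The resulting sum $f(q,\ga)$ depends on $q$ only through the resolvents. By Lemma \ref{form} it is meromorphic in $q$.

Put $u=\al q-\frac35$ and $v=\al\ga$. Since $v<-\frac45$, the interval $-1<u<-\frac95-v$ is not empty. On this interval all denominators are positive, and the time integrals combine to give
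\[
f(q,\ga)=\frac{\mu^2}{8\pi^2}\,I_2(u,v)\,.
\]
This identity extends to all $q$ if $I_2$ is understood as the product of Gamma functions. We set $q=-\al/4$ and let $\ga\to-\al$. No denominator vanishes at the limit point, and the forms $W_\ga$ are uniformly bounded and weakly continuous in $\ga$. So $f$ converges to $\ph_{01}$. Using $\Delta(x)\Delta(1-x)=1$ and $\Delta(-\frac15)=-25\,\Delta(\frac45)$, we find
\be\label{c01}
\ph_{01}=\frac{\mu^2}{8\pi^2}\,I_2\big(-\tfrac45,-\tfrac45\big)=-\frac{25\mu^2}{4}\,\Delta(\tfrac15)\Delta(\tfrac35)^3=-\kappa^2\,.
\ee

Rescaling the isomorphism on one summand multiplies $\ph_{01}$ and $\ph_{10}$ by reciprocal factors. By \eqref{c01} we can make both equal to $i\kappa$. Comparison of \eqref{c11} with \eqref{OPE} shows that $\ph_{11}=i\kappa\,\Phi_{11}$.
\end{proof}

\subsection{The spectrum}

We can now state and prove the main result.

\begin{thm}\label{main}
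For $\tau>0$ all traces and integrals in \eqref{Z} converge, and $Z(\tau,\la)$ is an entire function of $\la$. Let $\la>0$, and define $\mu>0$ by \eqref{main:1}. Then there exist a positive definite scalar product on $\Mc$ and a self-adjoint operator $H_\la$ on the completion $\Kc$ with the following properties.
\begin{enumerate}
\item[(i)] The projections $p_E$ extend to bounded operators which separate the points of $\Kc$. The operator $H_\la$ is given by the matrix \eqref{HLY}, in the sense that for all $\psi$ in its domain
\[
p_EH_\la\psi=E\,p_E\psi+\la\lim_{\ep\downarrow0}\sum_{E'}e^{-\ep E'}p_EU\,p_{E'}\psi\,.
\]
\item[(ii)] $H_\la$ is unitarily equivalent to the restriction of $H_{\mathrm{sG}}(\mu)$ to a reducing subspace. In particular it is bounded below, and it has an orthonormal basis of eigenvectors with real eigenvalues $E_j(\la)\to\infty$.
\item[(iii)] $\sum_je^{-\tau E_j(\la)}=Z(\tau,\la)$ for all $\tau>0$.
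\item[(iv)] The eigenvalues have no branch points on the positive axis. Under a small change of $\la$, each eigenvalue splits into finitely many real analytic functions of $\la$.
\end{enumerate}
\end{thm}

\begin{proof}
We work in $\Hc^{0,0}$. Let $\bar A$ be the closed subspace of all $\psi$ such that $\Pi_E\psi\in A$ for every $E$, and define $\bar B$ in the same way. By Proposition \ref{K}(a),
\[
\psi=\lim_{\ep\downarrow0}\sum_Ee^{-\ep K}\Pi_E\psi\,.
\]
So $\bar A$ and $\bar B$ are the closures of $A$ and $B$. Clearly $A\cap\bar B=B$. Therefore the Hilbert space $\Kc=\bar A/\bar B$ is a completion of $A/B=\Mc$. The $\Pi_E$ induce bounded extensions of the $p_E$, and these separate points. On $\Mc$ the operator $K$ induces $H_*$. By \eqref{blocks} and Proposition \ref{constants}, the operator $\Pi_EW_-\Pi_{E'}$ induces $\frac{\kappa}{2\pi}\,p_EU\,p_{E'}$.

Regrouping the Dyson series by powers of $\nu$ gives
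\be\label{Dyson}
e^{-\tau H(\nu)}=\sum_{n\ge0}(-\nu)^n\int_{s_0+\dots+s_n=\tau}e^{-s_0K}W_-e^{-s_1K}\cdots W_-e^{-s_nK}\,ds\,,
\ee
with absolute convergence in trace norm. For positive $s_i$ we expand each factor $e^{-s_iK}$ by Proposition \ref{K}(a). The rank of $\Pi_E$ is $e^{o(E)}$, so this expansion also converges in trace norm. Each of its terms preserves $\bar A$ and $\bar B$. Hence $e^{-\tau H(\nu)}$ induces a trace class semigroup on $\Kc$. Comparing \eqref{Dyson} with \eqref{Z} term by term, we obtain
\be\label{trace}
\Tr_{\Kc}\,e^{-\tau H(\nu)}=Z\Big(\tau,\frac{\kappa\nu}{2\pi}\Big)\,,\qquad\nu\in\CC\,.
\ee
This proves the first assertion of the theorem.

Now take $\nu=\mu$, so that $\kappa\nu/2\pi=\la$ and $H(\nu)=H_{\mathrm{sG}}(\mu)$. A closed subspace which is invariant under a self-adjoint semigroup reduces it. So $\bar A\ominus\bar B$ reduces $H_{\mathrm{sG}}(\mu)$. We identify this subspace with $\Kc$ and let $H_\la$ be the restriction. This proves (ii), and (iii) is \eqref{trace}.

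A vector $\psi$ in the domain of $H_\la$ lies in $\bar A\cap\Hc_+$, and $e^{-\ep K}\psi\to\psi$ in $\Hc_+$. Therefore
\[
\Pi_EH(\mu)\psi=K\Pi_E\psi+\mu\lim_{\ep\downarrow0}\sum_{E'}\Pi_EW_-e^{-\ep K}\Pi_{E'}\psi\,.
\]
Modulo $B$ this is the formula in (i).

For (iv), keep $\mu$ and $\Kc$ fixed and vary $\nu$. The generators induced on $\Kc$ form a holomorphic family with compact resolvents and with eigenvalues $z_j(\nu)$ in a sector. Let $\nu>0$ and $\la'=\kappa\nu/2\pi$. By Lidskii's theorem, \eqref{trace}, and (iii) applied to $\la'$,
\[
\sum_je^{-\tau z_j(\nu)}=\sum_je^{-\tau E_j(\la')}\,,\qquad\tau>0\,.
\]
Such a sum determines its exponents with their multiplicities, as one sees by letting $\tau\to\infty$ and removing the leading terms successively. So the $z_j(\nu)$ are the real numbers $E_j(\la')$. Near $\nu=\mu$ the eigenvalues are given by Puiseux series. All their branches are real on both sides of $\mu$, and this excludes fractional powers.
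\end{proof}

The last argument also shows that the spectrum does not depend on our construction. Any other sectorial realization of \eqref{HLY} whose semigroup has the trace \eqref{Z} has the same eigenvalues, with the same algebraic multiplicities. The sign of $\la$ enters only through \eqref{main:1}. For $\la<0$ the product $\mu\nu$ is negative, and no choice of these parameters makes $H(\nu)$ self-adjoint.

The scalar product on $\Kc$ depends on $\la$, and we do not claim that the local fields are symmetric with respect to it. Nor have we proved that the eigenvalues of the truncated matrices of \cite{YZ} converge to the $E_j(\la)$. It would be interesting to treat all the models $M(2,2n+1)$, which correspond to $\al^2=4/(2n+1)$. The proof of Lemma \ref{products} needs $\al^2>1/2$, so for $n\ge4$ the products at equal times would have to be renormalized.

\end{document}
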